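\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Conj}[equation]{Conjecture}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
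\newcommand{\sW}{\mathsf{W}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The global twisted Gan-Gross-Prasad conjecture and its refinement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove the global twisted GGP conjecture for every biquadratic extension of number fields and every generic discrete parameter, with no local hypotheses. For tempered representations we also prove the refined conjecture, an exact formula for the central value of the twisted Asai $L$-function.
\end{abstract}
\maketitle

\section{Problem, Conjecture and Results}

Gan, Gross and Prasad \cite{GGP} have conjectured that the central value of a twisted Asai $L$-function is governed by periods of cusp forms on unitary groups against theta functions. Chen and Gan \cite{CG} proved the local counterpart for parameters which are sums of conjugate self-dual characters, and suggested the global conjecture for those parameters as a next step. Here we prove the global conjecture for all generic parameters, together with its refinement.

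\subsection{Biquadratic extension}
Let $F$ be a number field with adele ring $\A$. Let $E=F(\delta)$ and $K=F(j)$ be distinct quadratic extensions, with $\delta^2,j^2\in F$. Put $L=EK$ and $\iota=\delta j$, and let $\sigma$ and $\tau$ generate the Galois groups of $L/K$ and $L/E$. Let $\eta$ and $\eta_{L/K}$ be the quadratic characters of $E/F$ and $L/K$. Fix a non-trivial character $\psi$ of $\A/F$ and a Hecke character $\mu$ of $E$ extending $\eta$.

\subsection{Periods and $L$-functions}
Let $V$ be an $n$-dimensional skew-Hermitian space over $E$, and put
\[ H=\U(V)\subset G=\Res_{K/F}\U(V_K). \]
Let $\omega$ be the Weil representation of $H(\A)$ attached to $(\psi,\mu)$, with theta functions $\theta(h,\phi)$. For a cusp form $e$ on $[G]=G(F)\bs G(\A)$, set
\[ \cP(e,\phi)=\int_{[H]}e(h)\ol{\theta(h,\phi)}\,dh. \]
A \emph{generic parameter} is an isobaric sum $\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_d$ on $\GL_n(\A_L)$ of distinct unitary cuspidal representations, such that each $L(s,\Pi_i,\As_{L/K}^{(-1)^{n-1}})$ has a pole at $s=1$. We consider the completed $L$-functions
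\[ L(s)=L(s,\Pi,\As^+_{L/E}\otimes\mu^{-1}),\qquad L(s,\Ad)=L(s,\Pi,\As_{L/K}^{(-1)^n}), \]
and put $\Delta_H=\prod_{i=1}^nL(i,\eta^i)$ and $\Delta_G=\prod_{i=1}^nL(i,\eta_{L/K}^i)$. For a tempered representation $\pi_v$ of $G(F_v)$, the local period is the Hermitian form on $\pi_v\otimes\ol{\omega_v}$ given by
\[ \alpha_v(e,e';\phi,\phi')=\int_{H(F_v)}\la\pi_v(h)e,e'\ra\ol{\la\omega_v(h)\phi,\phi'\ra}\,dh_v . \]

\subsection{Twisted GGP problem}

\begin{Conj}[\cite{GGP}]\label{C}
Let $\Pi$ be a generic parameter.
\begin{enumerate}
\item $L(\frac12)\ne0$ if and only if there are a space $V$ and a cuspidal representation $\pi$ of $G(\A)$, with weak base change $\Pi$, on which $\cP$ is non-zero.
\item Suppose that $\Pi$ is tempered at every place. Let $\pi$ be cuspidal with weak base change $\Pi$. Then for factorizable $e\in\pi$ and $\phi\in\omega$,
\[ |\cP(e,\phi)|^2=2^{-d}\,\mathcal L\prod_v\frac{\alpha_v(e_v,e_v;\phi_v,\phi_v)}{\mathcal L_v},\qquad \mathcal L=\frac{\Delta_G}{\Delta_H}\cdot\frac{L(\frac12)}{L(1,\Ad)}. \]
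\end{enumerate}
\end{Conj}

In (2), $\mathcal L_v$ is the local factor of $\mathcal L$. The period, the Petersson product and the $L^2$-product on the Schr\"odinger model of $\omega$ use Tamagawa measures, and the local measures and inner products are factorizations of these.

The analogous statements for $K=F\times F$ are due to Boisseau, Lu and Xue \cite{BLX}. In the twisted case, Le \cite{Le} has proved the local conjecture for tempered parameters in odd residual characteristic. Globally, after work of D.~Wang \cite{Wa}, the best result is that of Lu, Wang and Zhang \cite{LWZ}. They prove (1) under hypotheses which include the following:
\begin{itemize}
\item $\Pi$ is cuspidal, tempered, and supercuspidal above two split places;
\item all archimedean and dyadic places split in $L$;
\item the fields and $\Pi$ are unramified wherever both $E$ and $K$ are non-split.
\end{itemize}
They leave (2) open.

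\subsection{Main result}

\begin{Thm}\label{T}
Both parts of Conjecture \ref{C} hold, for all $n$, $F$, $E$ and $K$.
\end{Thm}

The proof also shows that $L(s)$ is holomorphic at $\frac12$. The case $d=n$ is the problem raised at the end of \cite{CG}.

\begin{Cor}\label{Cor}
Let $\Pi$ be a generic parameter which is tempered at every place.
\begin{enumerate}
\item $L(\frac12)\geq0$.
\item A cuspidal $\pi$ with weak base change $\Pi$ has non-zero period if and only if $L(\frac12)\neq0$ and every $\pi_v\otimes\ol{\omega_v}$ has a non-zero $H(F_v)$-invariant functional.
\end{enumerate}
\end{Cor}

For non-tempered generic parameters, which are not expected to exist, we prove only the packet form (1) of Conjecture \ref{C}.

\subsection{Idea of proof}
We compare the relative trace formulas of \cite{Wa,LWZ}, which are twisted forms of those of Liu \cite{Liu}. We need neither a transfer of all test functions nor a regularization of singular terms.

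In \S\ref{S2} we construct the transfer over an open set of orbits. In \S\ref{S3} a wave front argument shows that this set is large enough. We also show that every generic unitary unramified representation at a split place is detected by test functions whose support forces absolute convergence. For such functions the geometric comparison reduces to the Siegel-Weil formula in rank one (\S\ref{S4}). In \S\ref{S5} we prove by a global argument that multipliers preserve the transfer. This lets us isolate $\Pi$ by the method of \cite{BLZZ} and gives (1). The same fact about multipliers yields the local identities needed for (2) in \S\ref{S6}.

\subsection{Conventions}\label{conv}
We use the endoscopic classification for unitary groups \cite{Mok,KMSW}, and our results are unconditional to the same extent as it is. We need the following facts.
\begin{itemize}
\item[(E1)] A cuspidal representation $\pi$ of a unitary group has an isobaric weak base change, which is cuspidal if $\pi$ is supercuspidal at a split place. If the base change is a generic parameter, it is compatible with the local correspondence at every place, and $\pi$ has multiplicity one.
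\item[(E2)] A tempered packet consists of the constituents, each occurring once, of the representations induced from a discrete packet. The cuspidal support, or infinitesimal character, of a local base change is the base change of that of the representation (see \cite{Moe}).
\end{itemize}

Local Haar measures come from self-dual measures on Lie algebras. Outside a large finite set $S$ of places we rescale them so that hyperspecial subgroups have volume $1$. A family of constants $(c_v)$ is \emph{negligible} if almost all $c_v$ equal $1$ and $\prod c_v=1$. Examples are $|a|_v^{1/2}$ and $\eta_v(a)$ for $a\in F^\times$, and $\epsilon(\frac12,\eta_v,\psi_v)$. At archimedean places, tensor products are completed and functionals are continuous.

Put $G'=\Res_{L/F}\GL_n$, $H_1=\Res_{E/F}\GL_n$ and $H_2=\Res_{K/F}\GL_n$. Let $\eta'=\eta_{L/K}^{n-1}\circ\det$ on $H_2$. The group $H_1$ acts on Schwartz functions of a row vector $z\in E^n$ by
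\[ \Omega(h)\Phi(z)=\mu(\det h)^{-1}|\det h|_E^{1/2}\Phi(zh). \]
Test functions are elements of $\cS(G'\times E^n)$ on one side and of $\bigoplus_V\cS(G)\otimes\ol\omega\otimes\omega$ on the other. We call them $f'$ and $f=(f^V)$, and write formulas for pure tensors $f'\otimes\Phi$ and $f\otimes\ol{\phi_1}\otimes\phi_2$. Outside $S$, the \emph{basic} test functions consist of characteristic functions of integral points, with $f^V=0$ if $V$ has no self-dual lattice.

\section{Weil representations and orbital integrals}\label{S2}

In this section $k=F_v$, and we drop $v$ from the notation.

\subsection{Matrix coefficients}
We regard $V$ as a Hermitian space, whose form $(\cdot,\cdot)$ is a suitable fixed rational multiple of $\delta$ times the given one. Let $\Herm(V)$ be the space of self-adjoint operators.

\begin{Lem}\label{Wig}
There is an $H$-equivariant isomorphism $\phi\otimes\ol{\phi'}\mapsto\sW_{\phi,\phi'}$ from $\omega\otimes\ol\omega$ to $\cS(V)$, unitary up to a scalar, with the following property. If $r\in\Herm(V)$ and $u=1+\delta r$ is invertible, then
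\[ \la\omega(u^*u^{-1})\phi,\phi'\ra=\mu(\det u)^{-1}|\det u|_E^{1/2}\int_V\sW_{\phi,\phi'}(v)\psi((rv,v))\,dv. \]
Globally, $\theta(h,\phi)\ol{\theta(h,\phi')}=\sum_{v\in V}\sW_{\phi,\phi'}(h^{-1}v)$.
\end{Lem}

\begin{proof}
The space $\omega\otimes\ol\omega$ carries the Weil representation of $\U(V\oplus V^-)$, on which the first copy of $H$ acts through $\omega$ \cite{HKS}. Take the model on $\cS(V)$ attached to the parabolic $P$ stabilizing the diagonal. There the inner product is evaluation at $0$, and the theta functional is summation over $V$. Let $\sW$ be the Fourier transform of the function in this model.

For $t=u^*u^{-1}$, the matrix of $(t,1)$ relative to the diagonal and antidiagonal is $\frac12\left(\begin{smallmatrix}t+1&t-1\\t-1&t+1\end{smallmatrix}\right)$. This equals $p\bar n$, where $p\in P$ acts on the diagonal by $u^*$ and $\bar n$ is the opposite unipotent element with entry $-\delta r$. The usual formulas for the action of $p$ and $\bar n$ give the result.
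\end{proof}

\subsection{Orbits}
Let $C$ be the torus $\{x_0+\iota x_1: x_0^2-\iota^2x_1^2=1\}$, and let $B=\operatorname{Sym}^nC$ be the variety of its subschemes of length $n$. A point $b\in B(k)$ is a pair $(R,x)$, where $R$ is a commutative $k$-algebra of dimension $n$ generated by the coordinates of $x\in C(R)$. Write $R_E=R\otimes_kE$, and similarly for $K$ and $L$.

We call $b$ \emph{regular} if $R$ is \'etale. We call it \emph{liftable} if $x=\gamma/\tau\gamma$ with $\gamma=c/\sigma c$ for some $c\in R_L^\times$. The map of tori $c\mapsto x$ is surjective, with kernel $(\Res_{E/k}\mathbb G_m\times\Res_{K/k}\mathbb G_m)/\mathbb G_m$. So $c$ is unique up to $R_E^\times R_K^\times$. If $E$ or $K$ is split, every point is liftable.

For $g\in G$ put $x(g)=g\tau(g)^{-1}$. For $g\in G'$, let $\sigma_g=g\circ\sigma\circ g^{-1}$, a semilinear involution of $L^n$, and put $x'(g)=(\sigma_g\tau)^2$. Both operators have the form $x_0+\iota x_1$, with commuting $E$-linear $x_0,x_1$ satisfying the equation of $C$. In the first case the $x_i$ are self-adjoint. In the second they commute with $\sigma_g$ and $\tau$. Characteristic polynomials give maps $G\to B\leftarrow G'$, invariant under $H\times H$ and $H_1\times H_2$. If $g$ lies above $(R,x)$, then $R$ acts on $V$, respectively on $E^n$.

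\begin{Lem}\label{obs}
The following hold both locally and over $F$.
\begin{enumerate}
\item If $g\in G'$ and $x'(g)$ has a cyclic vector, then $g$ lies above a liftable point.
\item If $g\in G$ lies above a regular point which is not liftable, then its stabilizer in $H\times H$ (adelic, in the global case) fixes no non-zero functional on $\ol\omega\otimes\omega$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Identify $E^n$ with $R_E$. Then $\sigma_g=\gamma\sigma$ with $\gamma\,\sigma(\gamma)=1$, and $x=\gamma/\tau\gamma$. Apply Hilbert's Theorem 90.

(2) For $\varepsilon\in R^\times/\Nm R_E^\times$, let $V_\varepsilon$ be $R_E$ with the form $\operatorname{Tr}_{R_E/E}(\varepsilon\, v\,\sigma v')$. The operators $x(g)$ and $g^{-1}x(g)g$ identify $V$ with some $V_\varepsilon$ and some $V_{\varepsilon'}$. Then $g$ becomes an element of $R_L^\times$ with $\varepsilon'=\varepsilon g\,\sigma(g)$ and $x=g/\tau g$. As the point is not liftable, $\varepsilon'/\varepsilon$ is not a norm, hence not a norm at some place of $R$. There the stabilizer is a compact group $\U(1)$, and its two Weil representations have no character in common by theta dichotomy \cite{HKS}.
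\end{proof}

\subsection{Matching}
A \emph{frame} consists of an \'etale subalgebra $R\subset M_n(k)$ of dimension $n$, a row vector $z$ with $zR=k^n$, and an element $c\in R_L^\times\subset G'$ lying above a regular point. Frames give normal representatives in the sense of \cite{Wa,LWZ}. Put $\gamma=c/\sigma c$ and $c\cdot\sigma\tau(c)=y_0+\iota y_1$ with $y_i\in R$, and define
\[ \Delta=\eta\big(\det(zy_0^{n-1},zy_0^{n-2}y_1,\dots,zy_1^{n-1})\big). \]
This Vandermonde determinant is non-zero because $x'(c)=(y_0+\iota y_1)/(y_0-\iota y_1)$.

Transport the measure of $k^n$ to $R$ by $r\mapsto zr$. Give $T=\{t\in R_E:t\,\sigma t=1\}$ the Haar measure $|\det u|_E^{-1}dr$, where $t=u/\sigma u$ and $u=1+\delta r$. For each $\varepsilon$ we have $T\subset\U(V_\varepsilon)$ and $\gamma\in\U(V_{\varepsilon,K})$. For $u\in R_E^\times$ define
\begin{align*}
\xi'(u)&=\Delta\int_{H_1\times H_2}f'(h_1^{-1}ch_2)\,\Omega(h_1)\Phi(zu)\,\eta'(h_2)\,dh,\\
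\xi(u)&=\frac{\mu(\det u)}{|\det u|_E^{1/2}}\sum_\varepsilon\int_{T\bs H\times H}f^{V_\varepsilon}(h_1^{-1}\gamma h_2)\,\la\omega(\tfrac{\sigma u}{u}h_2)\phi_2,\omega(h_1)\phi_1\ra\,dh.
\end{align*}

Let $\cI(R)$ be the space of smooth functions on the primitive vectors of $R_E\simeq R^2$ which transform under $R^\times$ by $(\eta|\cdot|^{-1})\circ\Nm$. It is a unitary principal series of $\SL_2(R)$. In $\xi'$, the inner integral over $R^\times$ is a Godement section of $\cI(R)$. In $\xi$, the integrand is a Siegel-Weil section, by Lemma \ref{Wig}. These sections have moderate growth in $h$ and the orbits are closed, so both integrals converge in $\cI(R)$. They vary continuously with the frame.

We say that $f'$ and $f$ \emph{match} if $\xi'=\xi$ for all frames. Frames above the same point differ by conjugation and by $c\mapsto cuw$ with $u\in R_E^\times$, $w\in R_K^\times$. These operations change $\xi'$ and $\xi$ in the same way, so one frame above each point suffices. Matching is preserved when both functions are multiplied by a function on $B(k)$. It is also preserved by central translation by $\lambda\in L^\times$ and $\lambda/\sigma\lambda$, which does not change $\Delta$.

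If $E$ is split, then $G'=G\times G$ and $\Omega=\ol\omega\otimes\omega$. Directly from the definitions, $f'\otimes(\ol{\phi_1}\otimes\phi_2)$ matches a negligible multiple of
\begin{equation}\label{split}
f\otimes\ol{\phi_1}\otimes\phi_2,\qquad f(g)=\int_Gf'(gy,y)\,dy.
\end{equation}
At such places we always use this transfer. It is compatible with base change of Hecke operators.

\subsection{Reduction to the Jacquet-Rallis case}
Let $k_n$ be the space of column vectors. Schwartz functions $\cF'$ on $M_n(k)\times k^n\times k_n$ and $\cF^V$ on $\Herm(V)\times V$ are said to \emph{JR-match} if
\begin{multline*}
\eta(\det(z,zA,\dots,zA^{n-1}))\int_{\GL_n(k)}\cF'(g^{-1}Ag,zg,g^{-1}w)\eta(\det g)\,dg\\
=\int_H\cF^V(h^{-1}A'h,h^{-1}v)\,dh
\end{multline*}
for all regular semisimple $(A,z,w)$ and $(A',v)$ with the same characteristic polynomial and with $zA^iw=(A'^iv,v)$ for all $i$. We use four known results.
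\begin{itemize}
\item[(J1)] At almost all places, the characteristic functions of integral points JR-match \cite{Yun,BP2}.
\item[(J2)] If $k$ is $p$-adic, every function on either side has a JR-match \cite{Z}. If $k=\R$, this holds for a dense subspace \cite{X1}.
\item[(J3)] Fourier transform in the first variable preserves JR-matching, up to constants which depend on $V$ and are negligible for global $V$ \cite{Z,X1}.
\item[(J4)] If $k$ is $p$-adic, the orbital integrals of $|\cF'|$ and $|\cF^V|$, taken without $\eta$, are square integrable in the invariants \cite[\S4]{Z}.
\end{itemize}

For $p\in L[t]$ put $\gamma_p=p/\sigma p$ and $x_p=\gamma_p/\tau\gamma_p$. Let $b$ be liftable. Choose a coordinate $t$ on the rational curve $C$ with its pole outside $b$, so that $R=k[t]/(a_0)$. By smoothness, $c$ extends to a lift of the tautological point of $C$ over $k[t]/(a_0^2)$. Represent this lift by $p$. Then $x_p$ is \'etale along $a_0=0$. Hence it identifies a semi-algebraic neighbourhood $U$ of $a_0$ in the space of monic polynomials with a neighbourhood of $b$, in such a way that $k[t]/(a)\simeq R$ at each point. We call $(p,U)$ a \emph{chart}. A subscript $U$ denotes the part of a space lying above $U$.

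\begin{Lem}\label{chart}
The map $(A,h)\mapsto\gamma_p(A)h$ is an isomorphism $\Herm(V)_U\times H\to G_U$. The map $(h_1,h_2,A)\mapsto h_1^{-1}p(A)h_2$ is a principal $\GL_n(k)$-bundle $H_1\times H_2\times M_n(k)_U\to G'_U$.
\end{Lem}

\begin{proof}
For $g\in G_U$, let $A$ be the action of $t\in R$ on $V$. Then $x(g)=x(\gamma_p(A))$, so $\gamma_p(A)^{-1}g\in H$.

For $g\in G'_U$, let $A_1$ be the action of $t$ on $E^n$. The involution $\sigma_1=p(A_1)^{-1}\sigma_g\,p(A_1)$ satisfies $(\sigma_1\tau)^2=x_p(A_1)^{-1}x'(g)=1$. By Hilbert's Theorem 90, $\sigma_1=h_1^{-1}\sigma h_1$ for some $h_1\in H_1$, unique up to $\GL_n(k)$. Then $A=h_1A_1h_1^{-1}$ lies in $M_n(k)$, and $g\in h_1^{-1}p(A)H_2$.
\end{proof}

For a single fibre, this proof also works over $F$. It works over the integers of an unramified place too, if the chart is integral.

To $f^V$ supported above $U$ we attach
\[ \cF^V(A,\cdot)=\int_Hf^V(\gamma_p(A)h)\,\sW_{\omega(h)\phi_2,\phi_1}\,dh. \]
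On the other side, let $\Psi$ be an $\cS(E^n)$-valued Schwartz function on $H_1\times H_2\times M_n(k)_U$. Let $f'$ be the integral of $\eta'(h_2)\Omega(h_1)^{-1}\Psi$ along the fibres of the bundle, and define $\cF'$ by
\[ \int_{H_1\times H_2}\Psi(h_1,h_2,A)(z+\delta z')\,dh=\int_{k_n}\cF'(A,z,w)\psi(z'w)\,dw. \]
The maps $f^V\mapsto\cF^V$, $\Psi\mapsto f'$ and $\Psi\mapsto\cF'$ are continuous surjections between Schwartz spaces above $U$.

\begin{Prop}\label{transfer}
\begin{enumerate}
\item Above $U$, $f'$ and $f$ match if and only if $\pm\cF'$ and $(c_0\cF^V)$ JR-match. The sign is a locally constant function on $U$, and $c_0$ is negligible.
\item At almost all places the basic test functions match.
\item On either side, a test function supported in a compact subset of the group above the liftable points has a match if $k$ is $p$-adic. It is a limit of functions having a match if $k$ is archimedean.
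\end{enumerate}
\end{Prop}

\begin{proof}
(1) Take the frame $(k[A],z,p(A))$ and $u=1+\delta r$. By Lemmas \ref{Wig} and \ref{chart},
\begin{align*}
\xi'(u)&=\Delta\int_{\GL_n(k)}\int_{k_n}\cF'(g^{-1}Ag,zg,g^{-1}w)\,\eta(\det g)\,\psi(zrw)\,dw\,dg,\\
\xi(u)&=\sum_\varepsilon\int_{T\bs H}\int_{V_\varepsilon}\cF^{V_\varepsilon}(h^{-1}Ah,h^{-1}v)\,\psi((rv,v))\,dv\,dh.
\end{align*}
Both converge absolutely, and these values determine the sections. The map $w\mapsto(r\mapsto zrw)$ identifies $k_n$ with the dual $R^*$. The moment map $v\mapsto(r\mapsto(rv,v))$ identifies $\coprod V_\varepsilon/T$ with $R^*$ outside null sets. It preserves measures up to a negligible constant, by the usual formula for Liouville measure. So the two expressions are the Fourier transforms on $R^*$ of the two Jacquet-Rallis orbital integrals. Finally, $\Delta$ differs from $\eta(\det(z,\dots,zA^{n-1}))$ by $\eta$ of the determinant of a change of basis of $k[t]/(a)$. This is locally constant in $a$.

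(2) Both sides vanish above non-integral points. An integral point has an integral lift, by Lang's theorem and Hensel's lemma. If the residue field has more than $n+1$ elements, it also has an integral chart. On its fibre, $\cF'$ and $\cF^V$ are then the functions in (J1), and the sign is $1$.

(3) Use a partition of unity on $B(k)$, then (1) and (J2). In the archimedean case the surjections above are open, so the preimage of a dense subspace is dense.
\end{proof}

Part (2) is essentially the fundamental lemma of \cite{Wa}.

\section{Test functions}\label{S3}

\subsection{Local distributions}
Let $N\subset\GL_n$ be the upper unipotent group and $P_n$ the mirabolic subgroup. Let $\psi_N$ be the character of $N(L)$ given by $\psi$ of the $\iota$-coordinate of $\sum u_{i,i+1}$. It is trivial on $N(E)$ and $N(K)$. Let $\Pi$ be a local component of a generic parameter, or a tempered base change. For $W$ in its Whittaker model, put
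\begin{align*}
Z(s,W,\Phi)&=\int_{N(E)\bs H_1}W(h)\,\Omega(h)\Phi(e_n)\,|\det h|_E^{s-1/2}dh,\\
\beta(W)&=\int_{N(K)\bs P_n(K)}W(h)\eta'(h)\,dh,\\
I_\Pi(s,f')&=\sum_WZ(s,\Pi(f')W,\Phi)\,\ol{\beta(W)}.
\end{align*}
Here $e_n=(0,\dots,0,1)$, and the sum is over an orthonormal basis for $\int_{N(L)\bs P_n(L)}|W|^2$.

The functionals $Z(s,\cdot,\cdot)/L_v(s)$ form an entire family which vanishes at no $s$. See \cite{JPSS,Fl,Ma} for finite places and \cite{Jac,BP4,JY} for archimedean places. Since $\beta\ne0$, the value $I_\Pi^\natural$ of $I_\Pi(s,\cdot)/L_v(s)$ at $s=\frac12$ is a non-zero distribution.

\begin{Lem}\label{WF}
There is an $f'$ which has a match and satisfies $I_\Pi^\natural(f')\ne0$.
\end{Lem}

\begin{proof}
Fix $\Phi$ such that $I^\natural_\Pi$ gives a non-zero distribution $D$ on $G'$. By Lemma \ref{obs}(1) and Proposition \ref{transfer}(3), it suffices to find $g$ in the support of $D$ with $x'(g)$ cyclic.

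The wave front set of $D$ consists of nilpotent covectors. For archimedean $k$ this holds because $D$ has an infinitesimal character, and for $p$-adic $k$ it is the main theorem of \cite{AGS}. Stratify $G'$ by the Jordan type of $x'(g)$. Choose $g$ in the support whose stratum has maximal dimension. Near $g$, the distribution $D$ is supported on this smooth stratum. Its wave front set therefore contains the conormal space at $g$ (see \cite{Aiz} for $p$-adic $k$). So this space consists of nilpotent elements, and the same is true over $\bar k$.

Over $\bar k$, the map $x'$ is the submersion $(g_1,\dots,g_4)\mapsto g_1g_2^{-1}g_3g_4^{-1}$ from $\GL_n^4$ to $\GL_n$. Its codifferential sends a matrix $Y$ to four conjugates of $\pm Y$. The conormal space at $x$ to a Jordan stratum in $\GL_n$ consists of the $Y$ which commute with $x$ and have trace zero on each generalized eigenspace. If $x$ is not cyclic, some generalized eigenspace is a sum of two non-zero $x$-stable subspaces. A suitable combination of the two projectors is then conormal and not nilpotent. Hence $x'(g)$ is cyclic.
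\end{proof}

\subsection{Completely split places}
Let $v$ be finite and completely split in $L$. Then $H=\GL_n(k)$, $G=H\times H$ and $\omega=\cS(k^n)$, and we identify $x(g_1,g_2)$ with $g_1g_2^{-1}$.

Call $f\otimes\ol{\phi_1}\otimes\phi_2$ \emph{$+$regular} if, for every $g$ in the support of $f$, the matrix $x(g)$ is regular semisimple and every vector in the support of $\phi_1$ is cyclic for it. Define \emph{$-$regular} in the same way, using the Fourier transform of $\phi_1$ on $k_n$. A related condition is used for the Jacquet-Rallis trace formula in \cite{DZ}. As a match for such a function we take $f'=f\otimes e_\cK$ in \eqref{split}, suitably scaled, where $e_\cK$ is the idempotent of a small compact open subgroup $\cK$.

Let $\pi$ be irreducible, unitary, generic and unramified. Up to scalars there is a unique non-zero invariant functional $\ell$ on $\pi\otimes\ol\omega$ \cite{JPSS,Sun}. Put
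\[ J_\ell(f)=\sum_e\ell(\pi(f)e,\phi_1)\ol{\ell(e,\phi_2)}, \]
summing over an orthonormal basis. By uniqueness, $I^\natural_{\pi\otimes\pi^\vee}(f')$ is a fixed non-zero multiple of $J_\ell(f)$.

\begin{Lem}\label{reg}
For each sign there is a $\pm$regular $f$ with $J_\ell(f)\ne0$.
\end{Lem}

\begin{proof}
The automorphism $g\mapsto{}^tg^{-1}$ and the Fourier transform interchange the signs, so we treat $+$. Let $Q=MN_Q\subset G$ be the product of the upper and the lower Borel subgroups, with opposite $\bar Q=M\bar N$. Write $\pi=\Ind_Q^G\chi$ as a standard module, and put $z_0=(1,\dots,1)$. We claim that, up to a scalar,
\begin{equation}\label{open}
\ell(e,\phi)=\int_He(h)\,\ol{\omega(h)\phi(z_0)}\,dh.
\end{equation}
Let $\nu_1\ge\dots\ge\nu_n$ and $\nu_1'\ge\dots\ge\nu_n'$ be the exponents of the two factors of $\pi$. By \cite{LLSS}, this open orbit integral converges absolutely if $\nu_i+\nu_l'>-\frac12$ for $i+l\le n+1$ and $\nu_i+\nu'_l<\frac12$ for $i+l>n+1$. These inequalities hold, because the exponents lie in $(-\frac12,\frac12)$ and are symmetric about $0$. Uniqueness gives the claim. The same formula holds in the second standard realization $\pi=\Ind_{\bar Q}^G\bar\chi^{-1}$.

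Let $\phi_1=\phi_2=\phi$ be the characteristic function of a small neighbourhood of $z_0$, and let $\cK$ be a small principal congruence subgroup. Let $e^+$ and $e^-$ be the $\cK$-invariant sections supported on $Q\cK$ and $\bar Q\cK$ in the two realizations, with value $1$ at $1$. For these sections the integrand of \eqref{open} is non-negative and supported near $1$. Hence $\ell(e^-,\phi)\ne0$. In the same way $\ell(\pi(a)e^+,\phi)\ne0$ whenever $a\in M$ contracts $\bar N$.

Put $e_0=\sum_e\ol{\ell(e,\phi)}\,\pi(e_\cK)e$, so that $\la e_0,e^-\ra\ne0$. Then $e_0$ is non-zero at $1$ in the dual realization $\Ind_{\bar Q}^G\chi$. So the $M$-module generated by $e_0$ in the normalized Jacquet module $\pi_{\bar N}$ has $\chi$ as a quotient, and hence as a submodule. By Casselman duality the $\chi$-eigenspace of $\pi_{\bar N}$ is $\operatorname{Hom}_G(\Ind_Q^G\chi,\pi)$. This is a line, spanned by the image of $e^+$. Therefore some finite sum $\sum c_i\pi(a_i)e_0$, with $a_i\in M$, differs from $e^+$ by a sum of vectors $\pi(\bar n)y-y$.

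Let $a$ contract $\bar N$ strongly. As $HQ$ is open, $a\bar na^{-1}=hq$ with $h\in H$ and $q\in Q$ close to $1$. Then $h$ fixes $\phi$ and $a^{-1}qa$ fixes $y$, so $\ell(\pi(a)(\pi(\bar n)y-y),\phi)=0$. It follows that $\ell(\pi(aa_i)e_0,\phi)\ne0$ for some $i$. In other words, $J_\ell(f)\ne0$ for the characteristic function $f$ of $aa_i\cK$.

By the Iwahori factorization, $x(g)=\bar u\,t\,u$ on this coset. Here $u\equiv\bar u\equiv1$ modulo the maximal ideal, and $t$ is diagonal with strictly decreasing absolute values. Such a matrix has distinct eigenvalues and an eigenbasis congruent to the standard basis. So all vectors near $z_0$ are cyclic for it.
\end{proof}

\begin{Lem}\label{sc}
Suppose that $\mu$ is unramified at $v$. There is an $f$ which is both $+$regular and $-$regular, which kills every irreducible representation that is not supercuspidal, and which has $\xi\ne0$ for some frame.
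\end{Lem}

\begin{proof}
Let $I^+\subset\GL_n(k)$ be the pro-unipotent Iwahori subgroup. Let $\rho$ be the standard element normalizing $I^+$ whose $n$th power is a uniformizer. Let $\chi$ be an affine generic character of $I^+$ fixed by $\rho$. Define $f$ on $\rho I^+\times I^+$ by $f(\rho i_1,i_2)=\chi(i_1i_2^{-1})$, and extend it by zero. It acts non-trivially only on supercuspidal representations \cite{GR}.

Take $\phi_1=\phi_2=\phi\ne0$ invariant under $I^+$, with $\phi(0)=\hat\phi(0)=0$. Elements of $\rho I^+$ have Eisenstein characteristic polynomials, which gives both regularity conditions. Take a frame with $R=k[\rho]$ and $\gamma=(\rho,1)$. The integrand of $\xi(1)$ is supported where $h_1\in R^\times I^+$ and $h_2\in h_1I^+$, and there it equals $\la\phi,\phi\ra$.
\end{proof}

\section{Two relative trace formulas}\label{S4}

We now take global test functions which are basic outside $S$ and factorizable at the finite places. We call them \emph{admissible} if they are as in \S\ref{S3}, $+$regular at a place $v_+$ and $-$regular at a place $v_-$. We allow $v_+=v_-$. Put $\Theta(h,\Phi)=\sum_{z\in E^n}\Omega(h)\Phi(z)$ and
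\begin{align*}
I(s,f')&=\int_{[H_1]\times[H_2]}\sum_{g\in G'(F)}f'(h_1^{-1}gh_2)\,\Theta(h_1,\Phi)\,|\det h_1|_E^{s-1/2}\,\eta'(h_2)\,dh,\\
J(f)&=\sum_V\int_{[H]\times[H]}\sum_{g\in G(F)}f^V(h_1^{-1}gh_2)\,\ol{\theta(h_1,\phi_1)}\,\theta(h_2,\phi_2)\,dh.
\end{align*}
The sum over $V$ is finite.

\begin{Lem}\label{conv2}
For admissible test functions, the integrals over $h$ and sums over $g$ converge absolutely, for every $s$. In particular $I(s,f')$ is entire.
\end{Lem}

\begin{proof}
Let $h_1$ lie in a Siegel set, with torus part $a$, and let $h_1^{-1}gh_2$ lie in the support of the test function. It suffices to show that for every $m$ the theta function at $h_1$ is
\begin{equation}\label{decay}
O(\|a\|^{-m}\,\|h_1^{-1}gh_2\|^{m'})\quad\text{for some }m'.
\end{equation}
Indeed the test function absorbs the last factor, and what remains has polynomial growth of fixed degree in $h_1$.

On the unitary side, choose a simple root whose value at $a$ is at least a fixed positive power of $\|a\|$. Let $X$ be the corresponding isotropic subspace. If $x(g)$ does not preserve $X_K$, then conjugation by $a$ expands a non-zero rational entry of $x(g)$. So $\|h_1^{-1}gh_2\|$ dominates a positive power of $\|a\|$, and \eqref{decay} follows from moderate growth.

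Suppose that $x(g)$ preserves $X_K$. In the mixed model, the constant term of $\theta$ along the stabilizer of $X$ is a functional invariant under $X(\A)$ in the Heisenberg group. At $v_+$ it is therefore supported on a proper $x(g)$-stable subspace of $F_{v_+}^n$. But $\omega(h_1)\phi_1$ is supported there on vectors which are cyclic for $x(g)$. So the constant term vanishes at $h_1$, and approximation by the constant term gives \eqref{decay}.

On the other side, write $a=\operatorname{diag}(a_1,\dots,a_n)$, with the $a_i>0$ decreasing up to constants. Among the numbers $1,a_1,\dots,a_n$, two neighbours in size have ratio $\gg\|a\|^{1/n}$. So for some $l$, either $a_l/\max(1,a_{l+1})$ or $\min(1,a_l)/a_{l+1}$ is this large, where $a_0=\infty$ and $a_{n+1}=0$. As before we may assume that $x'(g)$ is block upper triangular of type $(l,n-l)$.

In the first case, only cyclic vectors contribute to $\Theta$, by the condition at $v_+$. Each has a non-zero coordinate among the first $l$, which gives rapid decay. In the second case apply Poisson summation. By the condition at $v_-$, each contributing column has a non-zero coordinate among the last $n-l$, and we conclude in the same way.
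\end{proof}

Let $R/F$ be a field extension. Let $\xi_v\in\cI(R_v)$ be sections which, outside a finite set $S'$, equal $L_v(1,\eta\circ\Nm)$ times the normalized spherical vector. Let $\xi_{S'}$ be the product of the $\xi_v$ for $v\in S'$ and of the normalized spherical vectors elsewhere. Define, by analytic continuation,
\[ \cE(\otimes\xi_v)=\lim_{\lambda\to0}L^{S'}(1+\lambda,\eta\circ\Nm)\sum_{u\in\mathbb P^1(R)}\xi_{S'}(u)\,\|u\|^{-\lambda}. \]
This is a continuous functional, independent of $S'$. If $R\supset E$, the pole of the $L$-function cancels a zero common to all the Eisenstein series. In both cases any holomorphic deformation of the section gives the same limit. For an \'etale algebra $R$, let $\cE$ be the tensor product of these functionals over its factors.

\begin{Prop}\label{geom}
Let $f'$ and $f$ be admissible. Only regular liftable points $b\in B(F)$ contribute to $I(\frac12,f')$ and $J(f)$. For a global frame above $b$, the contributions are $\cE(\otimes\xi'_v)$ and $\cE(\otimes\xi_v)$. Hence $I(\frac12,f')=J(f)$ if $f'$ and $f$ match everywhere.
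\end{Prop}

\begin{proof}
The first assertion follows from the condition at $v_+$ and Lemma \ref{obs}.

By Lemma \ref{chart}, the fibre of $G'(F)$ above $b$ is the orbit of $c$, with stabilizer $R^\times$. After unfolding, the inner integral is that of $\Theta(rh_1,\Phi)$ over $r\in\A_R^\times/R^\times$. Insert $\prod|r_i|^{\lambda_i}$, with one variable for each factor of $R$. The integral is entire in $\lambda$ by \eqref{decay}. Only cyclic vectors occur in $\Theta$. So for large $\lambda_i$ it unfolds to the Eisenstein series of the Godement section, and its value at $0$ is $\cE$ of that section. The outer integral converges in the space of sections, and $\prod\Delta_v=1$. This gives $\cE(\otimes\xi_v')$.

On the unitary side, the orbits above $b$, for all $V$ together, are indexed by $\varepsilon\in R^\times/\Nm R_E^\times$. Each has stabilizer $T$. The inner integral is
\[ \int_{[T]}\ol{\theta(th_1,\phi_1)}\,\theta(th_2,\phi_2)\,dt, \]
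and we treat it one factor $R_i$ of $R$ at a time.

If $R_i\not\supset E$, we use the Siegel-Weil formula for $(\U(1),\U(1,1))$ \cite{Ich}. It says that the theta integral, for the Tamagawa measure of volume $2$, is the Eisenstein series of the Siegel-Weil section at $\lambda=0$. Our measure is $L^{S'}(1,\eta\circ\Nm)$ times the Tamagawa measure, so we obtain $\cE$ of that section.

If $R_i\supset E$, the factor of $T$ is $\mathbb G_m$ and $\ol\omega\otimes\omega=\cS(\A_{R_i}^2)$. The matrix coefficient is then a Godement section. The constant term of $\theta(\cdot,\phi_1)$ along this factor vanishes, as in Lemma \ref{conv2}, so the argument for $G'$ applies.

Thus $b$ contributes the part of $\cE(\otimes\xi_v)$ coming from the families $(\varepsilon_v)$ which are global. The remaining families give incoherent Eisenstein series, which vanish at $\lambda=0$ by the functional equation.
\end{proof}

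\section{Proof of the main result: non-vanishing}\label{S5}

\subsection{Separating representations}
The next lemma is a case of a statement of Ramakrishnan \cite{Ra}. The short proof was suggested by the use of quadratic twists in \cite{Ji}.

\begin{Lem}\label{smo}
Two isobaric representations of $\GL_n(\A_L)$ are isomorphic if they agree above almost all places of $F$ which split completely in $L$.
\end{Lem}

\begin{proof}
Suppose not. Write their formal difference as $\sum m_i\,\rho_i|\cdot|^{s_i}$, with distinct terms, $m_i\ne0$, $\rho_i$ unitary cuspidal and $s_i$ real. After a twist, $0=s_1\le s_i$. Choose a quadratic character $\chi$ of $F$ ramified at a place where $L$ and all $\rho_i$ are unramified. For large $S$, the product
\[ \prod_iL^S\big(s+s_i,\rho_i\times\rho_1^\vee\otimes(\chi\circ\Nm_{L/F})\big)^{m_i} \]
involves only primes of degree $2$ over $F$. At those primes $\chi\circ\Nm_{L/F}$ is trivial, so the product is unchanged if $\chi$ is replaced by $1$. By the theorems of Jacquet-Shalika and Shahidi, its order at $s=1$ is $0$ for $\chi$ and $-m_1$ for $1$. This is a contradiction.
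\end{proof}

\subsection{Multipliers}
At a finite place, a \emph{multiplier} is an element of the Bernstein centre. Over a product of archimedean completions, it is one of the holomorphic functions of the infinitesimal character constructed in \cite{BLZZ}. These act continuously on the Schwartz algebra, with $\pi(\sm f)=\sm(\pi)\pi(f)$. The rapidly decreasing ones form a self-adjoint algebra which separates infinitesimal characters and has no common zero.

In both cases a multiplier $\sm'$ for $G'$ pulls back under base change to a multiplier $\sm$ for each $G$. This follows from (E2) and \cite[\S4]{BLZZ}.

\begin{Prop}\label{mult}
Let $k$ be a completion of $F$ or a product of archimedean completions. If $f'_k$ matches $f_k$, then $\sm'f'_k$ matches $\sm f_k$.
\end{Prop}

\begin{proof}
Choose another place $w$, finite and completely split, and use there the function of Lemma \ref{sc}. Complete to global test functions which match everywhere. They are admissible and their kernels are cuspidal. So Proposition \ref{geom} is an equality of absolutely convergent sums over cuspidal representations:
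\[ \sum_\Pi I_\Pi(f')=\sum_V\sum_\pi J_\pi(f^V). \]
This remains true after applying spherical Hecke operators at the completely split places outside $S$. By the Stone-Weierstrass theorem, Lemma \ref{smo} and (E1), each $I_\Pi(f')$ equals the sum of the $J_\pi(f^V)$ with $\pi$ of base change $\Pi$. Multiplying by $\sm'(\Pi)$ and summing again gives
\begin{equation}\label{mid}
I(\tfrac12,\sm'f')=J(\sm f).
\end{equation}

Frames are parametrized by triples $(A,z,p)$ in an open subset of an affine space. So the global frames with $\xi_w\ne0$ are dense among the frames over $k$. Fix one of them, above $b=(R,x)$. Since $R_w$ is a field and $w$ splits in $E$, the algebra $R$ is a field not containing $E$. Let $\zeta$ be the difference of the sections of $\sm'f_k'$ and $\sm f_k$ at this frame. By continuity it suffices to prove $\zeta=0$.

Choose a further finite place $u$ above which some place of $R$ is inert in $R_E$. By Proposition \ref{transfer}, every $\xi_u\in\cI(R_u)$ comes from a matching pair. At all remaining places we can choose matching pairs with non-zero sections. Let $\xi^\circ\ne0$ be the product of the sections away from $k$ and $u$.

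Multiply the pair at $u$ by characteristic functions of neighbourhoods shrinking to $b$. By \eqref{mid}, Proposition \ref{geom} and dominated convergence,
\[ \cE(\zeta\otimes\xi_u\otimes\xi^\circ)=0\quad\text{for all }\xi_u. \]
By strong approximation, the Eisenstein series of these sections vanish on all of $\SL_2(\A_R)$. Their constant terms give
\[ \zeta\otimes\xi_u\otimes\xi^\circ+M\zeta\otimes M\xi_u\otimes M\xi^\circ=0, \]
where $M$ denotes the normalized intertwining operators. The representation $\cI(R_u)$ is reducible, and $M$ has two distinct eigenvalues on it. Hence $\zeta=0$.
\end{proof}

\subsection{The spectral identity}
Fix a generic parameter $\Pi$, unramified outside $S$, and let $\chi$ be its cuspidal datum. We write $Z$ also for the global zeta integral, and $W_\varphi$ for the Whittaker coefficient of a function $\varphi$ on $[G']$.

\begin{Lem}\label{unfold}
Suppose that $\Phi(0)=0$. For $\operatorname{Re}s$ large and every Schwartz function $\varphi$ on $[G']/\R_{>0}$ with cuspidal support $\chi$,
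\[ \int_{[H_1]}\varphi(h)\Theta(h,\Phi)|\det h|_E^{s-1/2}dh=Z(s,W_\varphi,\Phi). \]
\end{Lem}

\begin{proof}
By continuity we may take $\varphi$ to be a pseudo-Eisenstein series. Unfold $\Theta$ and expand $\varphi$ along the columns of $N$, one at a time, as in \cite{Fl}. For Schwartz functions, all the intermediate integrals converge absolutely when $\operatorname{Re}s$ is large \cite[\S6]{BCZ}.

The non-trivial characters lead to $Z$. The trivial character in column $m+1$ gives a term whose inner integral is a period over $[\GL_{m,E}]$, against $\mu^{-1}|\cdot|^{s'}$, of the constant term of $\varphi$ of type $(m,n-m)$. On $\GL_m$, the cuspidal support of this constant term consists of twists of some of the $\Pi_i$. By the unfolding of Galois periods along Bruhat orbits \cite{JLR}, such a period vanishes unless
\[ \Pi_l^\tau\simeq\Pi_i^\vee\otimes(\mu\circ\Nm_{L/E})|\cdot|^{\lambda} \]
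for some $i,l,\lambda$, where $i=l$ is allowed.

Restricting central characters to $\A_K^\times$ gives $\lambda=0$. Now $\Pi_l^\tau$ and $\Pi_i^\vee$ are conjugate self-dual for $L/K$ with the same sign. But $\mu\circ\Nm_{L/E}$ restricts to $\eta_{L/K}$, so twisting by it changes the sign. Hence no such isomorphism exists.
\end{proof}

For a cuspidal $\pi$, put $J_\pi(f^V)=\sum_e\cP(\pi(f^V)e,\phi_1)\ol{\cP(e,\phi_2)}$.

\begin{Prop}\label{spec}
Let $f'$ and $f$ be factorizable, admissible and matching everywhere. Then $L^S(s)\prod_{v\in S}I_{\Pi_v}(s,f_v')$ is entire, and
\[ \sum_V\sum_\pi J_\pi(f^V)=\frac{2^{-d}}{L^S(1,\Ad)}\Big[L^S(s)\prod_{v\in S}I_{\Pi_v}(s,f'_v)\Big]_{s=1/2}, \]
where $\pi$ runs over the cuspidal representations with weak base change $\Pi$.
\end{Prop}

\begin{proof}
Central translations preserve matching and admissibility. After convolving with a function on the centre, we may therefore assume that the test functions kill all central characters trivial on $\R_{>0}$, except those determined by $\Pi$.

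Let $\Sigma$ be the set of completely split places outside $S$. We apply the isolation theorems of \cite[\S3]{BLZZ}. They give finite sums of products of archimedean multipliers and Hecke operators in $\Sigma$ with two properties. These operators take the value $1$ at $\Pi$. At the given level, they kill every cuspidal component of $L^2$ from which no induced representation has the Satake parameters of $\Pi$ in $\Sigma$. They can be chosen for $G'$ and the finitely many groups $G$ so as to correspond under base change (\cite[\S4]{BLZZ}, \cite[\S10.1]{BCZ}).

By Lemma \ref{smo}, only $\chi$ survives on $G'$. On $G$, the base change of a representation induced from a proper Levi subgroup contains a cuspidal summand together with its conjugate dual. It cannot be $\Pi$, since the $\Pi_i$ are distinct and conjugate self-dual. So only the cuspidal $\pi$ with base change $\Pi$ survive.

The modified test functions $f'_1$ and $f_1$ are finite sums of admissible functions, and they match by Proposition \ref{mult}. By Proposition \ref{geom},
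\[ \sum_V\sum_\pi J_\pi(f^V)=J(f_1)=I(\tfrac12,f_1'). \]

Let $\mathsf K(g,h)$ be the kernel of $f'_1$ on $[G']/\R_{>0}$. For fixed $h$ it is a Schwartz function of $g$ with cuspidal support $\chi$. The integral
\[ \varphi(g)=\int_{[H_2]/\R_{>0}}\mathsf K(g,h)\eta'(h)\,dh \]
converges in a space of functions of uniform moderate growth. On that space $Z(s,W_{\bullet},\Phi)$ is continuous for large $\operatorname{Re}s$. So Lemmas \ref{conv2} and \ref{unfold} give $I(s,f'_1)=Z(s,W_\varphi,\Phi)$ for such $s$.

The formula for Flicker-Rallis periods in \cite[Thm.~1.3.3.1 and \S8]{BCZ} says, with our measures, that $W_\varphi$ is the product of the normalized spherical Whittaker function outside $S$ and
\[ 2^{-d}\,\frac{L^S(s,\Pi,\As_{L/K}^{(-1)^{n-1}})}{L^S(s,\Pi\times\Pi^\vee)}\bigg|_{s=1}\cdot\bigotimes_{v\in S}\sum_W\ol{\beta(W)}\,\Pi_v(f'_v)W . \]
The ratio equals $L^S(1,\Ad)^{-1}$, and the unramified zeta integrals give $L^S(s)$. As $I(s,f_1')$ is entire, the proposition follows.
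\end{proof}

\subsection{Proof of Conjecture \ref{C}(1)}
Choose two completely split unramified places $v_\pm$ and include them in $S$. Use Lemma \ref{reg} there, and Lemma \ref{WF} at the other places of $S$. Proposition \ref{spec} shows that $L(s)$ is holomorphic at $\frac12$. It also shows that some $J_\pi$ is non-zero if $L(\frac12)\neq0$.

Conversely, suppose that $\cP(e,\phi)\ne0$ for factorizable $e\in\pi$ and $\phi$, unramified outside $S$. For $v\in S$, let $\varphi_v$ be an approximate identity of small support on $G(F_v)$. Put $f_v=(\varphi_v*\varphi_v^*)\otimes\ol{\phi_v}\otimes\phi_v$, with component $0$ for the other local spaces. Then
\[ J_{\pi'}(f)=\sum_{e'}|\cP(\pi'(\varphi)e',\phi)|^2\ge0 \]
for every $\pi'$, and this is positive for $\pi'=\pi$. So the finite sum $\sum J_{\pi'}(f)$ over all $\pi'$ with base change $\Pi$ is non-zero.

The point below $1\in G$ is liftable. By Proposition \ref{transfer}(3), the $f_v$ have matches after a small perturbation at the archimedean places. All the $\pi'$ have the same component at $v_\pm$, so the sum depends on $f_{v_\pm}$ only through the factor $J_\ell(f_{v_\pm})$. We may thus replace $f_{v_\pm}$ by the functions of Lemma \ref{reg} and keep the sum non-zero. Proposition \ref{spec} now gives $L(\frac12)\ne0$. \qed

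\section{Proof of the main result: the refined formula}\label{S6}

We return to a place $v$. Now $\Pi$ runs over the tempered representations of $G'$ which are base changes, and $\sum_\pi$ runs over the packet of $\Pi$ on $G$. Put
\[ I_\Pi(f')=I_\Pi(\tfrac12,f'),\qquad J_\pi(f)=\sum_e\alpha(\pi(f)e,e;\phi_1,\phi_2). \]
The integral $\alpha$ converges absolutely, uniformly in $\pi$. Indeed, on a split torus of $H$ the modulus character of $G$ is the square of that of $H$, and the coefficients of $\omega$ decay exponentially. Moreover $\alpha$ is positive semi-definite, since it gives the Plancherel decomposition of the representation induced from $\omega$ (as in \cite[\S6.2]{SV}).

We use the following results of Beuzart-Plessis \cite{BP3}. There is a measure $d\Pi$, whose density is positive almost everywhere, such that, up to negligible constants:
\begin{itemize}
\item[(P1)] $f(1)=\int\sum_\pi\operatorname{tr}\pi(f)\,d\Pi$ for $f\in\cS(G)$;
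\item[(P2)] for $\tilde f'(g)=\int_{H_2}f'(gh)\eta'(h)\,dh$ and $W_\Pi=\sum_W\ol{\beta(W)}\,\Pi(f')W$, one has $\|\tilde f'\|^2=\int\|W_\Pi\|^2d\Pi$;
\item[(P3)] $\int_{N(L)/N(K)}\tilde f'(g^{-1}u)\psi_N(u)\,du=\int W_\Pi(g)\,d\Pi$, with convergence in the space of tempered Whittaker functions.
\end{itemize}

\subsection{A local spectral identity}
The use of a regular nilpotent orbital integral in the next proof follows \cite{BP3}.

\begin{Prop}\label{loc}
There are constants $\kappa(V)\ne0$, negligible for each global $V$, such that for all $\Pi$ and all matching $f'$ and $f$,
\[ I_\Pi(f')=\sum_V\kappa(V)\sum_\pi J_\pi(f^V). \]
\end{Prop}

\begin{proof}
We first prove the identity integrated against $d\Pi$. Write $\doteq$ for equality up to a negligible constant. By (P1),
\[ \int\sum_\pi J_\pi(f^V)\,d\Pi\doteq\int_Hf^V(h)\la\omega(h)\phi_2,\phi_1\ra\,dh. \]
By (P3), and the continuity of $Z(\frac12)$ on tempered Whittaker functions,
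\[ \int I_\Pi(f')\,d\Pi\doteq\int_{N(E)\bs H_1}\int_{N(L)/N(K)}\tilde f'(h^{-1}u)\psi_N(u)\,du\ \Omega(h)\Phi(e_n)\,dh. \]
Both right hand sides involve only the fibre of $1$. So we may cut off to the chart $p(t)=1+\iota t$ around $a_0=t^n$. By Lemma \ref{Wig}, the first then becomes $\int_V\cF^V(0,v)\,dv$.

Let $\mathfrak n\subset\mathfrak b\subset M_n(k)$ be the strictly upper triangular and upper triangular matrices. Let $Y_0$ be the lower triangular nilpotent Jordan block. The map $(u,A)\mapsto u(1+\iota A)$ identifies $N(E)\times^{N(k)}\mathfrak n$ with $N(L)/N(K)$, and $\psi_N$ becomes $\psi(\operatorname{tr}Y_0A)$. Write a hat for the Fourier transform in $A$. The second expression becomes
\[ \int_{N(k)\bs\GL_n(k)}\int_{Y_0+\mathfrak b}\int_{k_n}\hat\cF'(g^{-1}Yg,e_ng,w)\,\eta(\det g)|\det g|\,dw\,dY\,dg. \]
The map $(g,Y)\mapsto(g^{-1}Yg,e_ng)$ identifies the quotient of $\GL_n(k)\times(Y_0+\mathfrak b)$ by $N(k)$ with the set of pairs consisting of a matrix and a cyclic vector. Its Jacobian is $|\det g|$. So the integral converges absolutely, which justifies the rearrangement. Up to a negligible sign, it equals
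\[ \int\hat\cF'(Y,z,w)\,\eta(\det(z,zY,\dots,zY^{n-1}))\,dY\,dz\,dw. \]

On both Jacquet-Rallis spaces, Haar measure is the product of the measure on the group and Lebesgue measure on the $2n$ invariants, up to negligible constants \cite{Z,BP3}. By Proposition \ref{transfer}(1) and (J3), the last integral is therefore
\[ \sum_V\kappa(V)\int\hat\cF^V(Y,v)\,dY\,dv=\sum_V\kappa(V)\int_V\cF^V(0,v)\,dv, \]
with $\kappa(V)$ as stated. After absorbing the other constants in $\kappa(V)$, we get the integrated identity.

Suppose that $E$ is a field. By Proposition \ref{mult}, the finite measure
\[ \Big(I_\Pi(f')-\sum_V\kappa(V)\sum_\pi J_\pi(f^V)\Big)d\Pi \]
annihilates all multipliers. A tempered representation of a $p$-adic or complex general linear group is determined by its cuspidal support or infinitesimal character. So the measure is zero by the Stone-Weierstrass theorem. Both sides of the identity are continuous in families of induced representations, so it holds for every $\Pi$.

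If $E$ is split we use \eqref{split}. Then $\cF'$ and $\cF^V$ can be identified, and (J3) is not needed. The integrated identity holds for all $f\in\cS(G)$, and uniqueness of the Plancherel decomposition gives the result.
\end{proof}

\subsection{Uniqueness}
Let $m(\pi)$ be the dimension of the space of $H$-invariant functionals on $\pi\otimes\ol\omega$. In odd residual characteristic the next statement is part of Le's theorem \cite{Le}. We also need it at real and dyadic places.

\begin{Prop}\label{uniq}
If $E$ and $K$ are both fields, then $\sum_V\sum_\pi m(\pi)\le1$.
\end{Prop}

\begin{proof}[Proof for $k=\R$]
We use Mackey theory, as \cite{GGP} does for $p$-adic principal series. Here $G=\GL(V)$, and $\pi$ is induced from a unitary character $\chi$ of a Borel subgroup. An $H$-orbit of flags is represented by a basis $(v_i)$ and an involution $w$ of the indices, with $(v_i,v_l)\ne0$ exactly when $l=w(i)$.

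The open orbits have $w=1$. As $V$ varies they are indexed by the signs of the $(v_i,v_i)$, and their stabilizers are $\U(1)^n$. By theta dichotomy they contribute one dimension in all.

Let $w\ne1$, and let $Q$ be the stabilizer of the flag. By Bruhat theory, it suffices to show that for each $m$ there is no $Q\cap H$-invariant functional on
\[ \chi\,\delta_Q^{1/2}\delta_{Q\cap H}^{-1}\otimes\operatorname{Sym}^m(\text{conormal space})\otimes\ol\omega. \]
Let $i$ be minimal with $l=w(i)\ne i$. Let $a>0$ act by $a$ on $v_i$ and by $a^{-1}$ on $v_l$. Counting roots gives $\delta_Q^{1/2}(a)=\delta_{Q\cap H}(a)=a^{2(l-i)}$. By the minimality of $i$, the weights of $a$ on the conormal space are non-negative.

The transvections along $v_i$ lie in $Q\cap H$ and act unipotently on the finite-dimensional factor. In the mixed model $\omega=\cS(\mathbb C)\otimes\omega_0$, the functional must therefore factor through a finite jet at $0$. The weights of $a$ on these jets are at least $1$. So the functional is zero.
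\end{proof}

\begin{proof}[Proof for $p$-adic $k$]
Let $\cH_\pi$ be the quotient of $\pi\otimes\ol\omega$ by the kernel of $\alpha$. We show that $\sum_V\sum_\pi\dim\cH_\pi=1$, and that every invariant functional factors through $\cH_\pi$. Step 1 uses the local integrability argument from the appendix of \cite{Z}. Step 3 follows the idea of \cite[\S6.4]{SV}.

\emph{Step 1: the rank of $\alpha$.} Put
\[ \mathbf J_\Pi(f)=\Big(\sum_e[\pi(f^V)e\otimes\ol{\phi_1}]\otimes\ol{[e\otimes\ol{\phi_2}]}\Big)_{V,\pi}\in\bigoplus_{V,\pi}\cH_\pi\otimes\ol{\cH_\pi}. \]
This map is surjective. On each side, pair two test functions by $(f_1,f_2)=\int\la h\cdot f_1,f_2\ra_{L^2}\,dh$. Here $h$ runs over $H\times H$, respectively $H_1\times H_2$, acting by translation and by $\ol\omega\otimes\omega$, respectively $\Omega\otimes\eta'$. By (P1) and (P2),
\[ (f_1,f_2)\doteq\int\la\mathbf J_\Pi(f_1),\mathbf J_\Pi(f_2)\ra\,d\Pi,\qquad (f_1',f_2')=\int c(\Pi)I_\Pi(f_1')\ol{I_\Pi(f_2')}\,d\Pi \]
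for some function $c$. The second formula uses that $Z(\frac12)$ spans the invariant functionals on $\Pi\otimes\Omega$. This follows from the Bernstein-Zelevinsky filtration, since the derivatives of a tempered $\Pi$ have non-negative central exponents.

Let $f_i'$ match $f_i$. Suppose that $f_1'$ and $f_1$ are supported above a chart so small that the maps of Lemma \ref{chart} have constant Jacobians. Each pairing is then a positive constant times the $L^2$-product of the Jacquet-Rallis orbital integrals, and (J4) justifies Fubini's theorem. So the two pairings are proportional, with a constant depending only on the chart.

Apply multipliers to $f_2$ and $f_2'$. The two integrands are then proportional for almost all $\Pi$. The exceptional set can be chosen independently of the test functions, since these spaces have countable dimension. For the remaining $\Pi$, the vectors $\mathbf J_\Pi(f)$ with $f$ supported above the liftable points span at most a line.

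Suppose that $\sum\dim\cH_\pi\ge2$. Pairing $\mathbf J_\Pi$ with a non-zero tensor orthogonal to this line gives a non-zero distribution $D$, which vanishes above the liftable points. It is given by a finite sum of functions
\[ g\mapsto\int_{H\times H}\la\pi(h_1^{-1}gh_2)e,e'\ra\,c_1(h_1)c_2(h_2)\,dh, \]
where the $c_i$ are coefficients of $\omega$ or $\ol\omega$. These integrals converge absolutely almost everywhere and are locally integrable. This follows from the identity $\int_\cK\Xi(h_1yh_2)\,dy=\Xi(h_1)\Xi(h_2)$ for the Harish-Chandra function of $G$, with $\cK$ a special maximal compact subgroup. By equivariance and Lemma \ref{obs}(2), the function representing $D$ also vanishes above the regular points which are not liftable. So $D=0$, a contradiction.

Thus $\sum\dim\cH_\pi\le1$ for almost all $\Pi$. In a family $\Ind_P^G(\pi_{0,\lambda})$ of unitary twists of a discrete series, the rank of $\alpha$ is lower semicontinuous. So the bound holds for all $\Pi$. The sum is non-zero by Proposition \ref{loc} and Lemma \ref{WF}. Hence it equals $1$, and the rank is constant in each family.

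\emph{Step 2: an estimate.} As $\omega$ is admissible, an invariant functional has the form $\ell(e,\phi)=\la\ell^\sharp(e),\phi\ra$ for an $H$-map $\ell^\sharp:\pi\to\omega$. By \cite{BO}, $G$ is a finite union of sets $HD\mathcal C$, where $\mathcal C$ is compact and $D$ is a split torus inverted by $\tau$.

Write elements of $D$ as $x_0+\iota x_1$. The $x_i$ generate a product of fields, each isomorphic to $k$ or $k(\iota)$, and none of these contains $E$. So the centralizer of $D$ in $H$ is a product of unitary groups for quadratic field extensions, and $\omega$ is admissible for it. The vectors $\ell^\sharp(\pi(a)e)$, $a\in D$, are fixed by one open subgroup of this centralizer. They therefore lie in one finite-dimensional space.

On each chamber of $D$, the function $a\mapsto\ell(\pi(a)e,\phi)$ equals a matrix coefficient of $\pi$. This is the wave front lemma, which holds because $HP$ is open when $\tau P$ is opposite to $P$. Hence $\|\ell^\sharp(\pi(g)e)\|\ll\Xi(a)$ for $g\in Ha\mathcal C$. By the estimates for Galois pairs in \cite[\S1]{BP1}, a function on $H\bs G$ with this bound is integrable against every Harish-Chandra Schwartz function $f$ on $G$. Thus
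\begin{equation}\label{temp}
\ell(\pi(f)e,\phi)=\int_{H\bs G}\int_Hf(hg)\,\la\omega(h)\ell^\sharp(\pi(g)e),\phi\ra\,dh\,dg.
\end{equation}

\emph{Step 3: invariant functionals.} Let $y\in\pi\otimes\ol\omega$ lie in the kernel of $\alpha$, with $\pi\subset\Ind_P^G(\pi_0)$. Fix a unit vector $e\in\pi$. By constancy of the rank, $y$ extends to a smooth family $y_\lambda$ in the kernel of $\alpha$, supported near $\lambda=0$. Average $y_\lambda\otimes e^*$ over the unitary intertwining operators. By Harish-Chandra's Plancherel theorem \cite{Wal}, we obtain a finite sum $\sum f_i\otimes\ol{\phi_i}$, with each $f_i$ Harish-Chandra Schwartz, such that:
\begin{itemize}
\item $\sum\pi(f_i)e\otimes\ol{\phi_i}=y$;
\item $\sum\pi'(f_i)e'\otimes\ol{\phi_i}$ lies in the kernel of $\alpha$ for all tempered $\pi'$ and $e'\in\pi'$.
\end{itemize}
By (P1), the second property gives $\sum\int_Hf_i(hg)\la\omega(h)\phi',\phi_i\ra\,dh=0$ for all $g$ and $\phi'$. By \eqref{temp}, $\ell(y)=0$.
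\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Conjecture \ref{C}(2)]
Fix $V$ and take $S$ large. By Propositions \ref{spec} and \ref{loc}, and by continuity,
\begin{equation}\label{final}
\sum_\pi J_\pi(f^V)=2^{-d}\frac{L^S(\frac12)}{L^S(1,\Ad)}\prod_{v\in S}\sum_{\pi_v}J_{\pi_v}(f_v^V)
\end{equation}
whenever $f_{v_\pm}$ are as in Lemma \ref{reg} and the other $f^V_v$ are compactly supported above the liftable points.

We remove these conditions one place at a time. At $v_\pm$, both sides are multiples of $J_\ell$, which is non-zero on the chosen function. If $E_v$ or $K_v$ is split, every point is liftable. At the remaining places, Proposition \ref{uniq} shows that both sides either vanish identically or are multiples of a single distribution
\[ f\mapsto\sum_e\ell(\pi_v(f)e,\phi_1)\ol{\ell(e,\phi_2)}. \]
This is non-zero on suitable functions of positive type supported near $1$. So \eqref{final} holds for all test functions at $S$.

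By (E1) the $\pi$ which contribute have distinct components at $S$. So we can choose $f^V$ to act as the projection onto $e$ on one of them and as zero on the other members of the packet. This gives
\[ |\cP(e,\phi)|^2=2^{-d}\frac{L^S(\frac12)}{L^S(1,\Ad)}\prod_{v\in S}\alpha_v(e_v,e_v;\phi_v,\phi_v) \]
for the measures of \S\ref{conv}. The Tamagawa measures on $G$ and $H$ are these measures divided by $\Delta_G^S$ and $\Delta_H^S$. Proposition \ref{loc}, applied to the basic functions, gives $\alpha_v=\mathcal L_v$ at almost all places. This proves the formula and completes the proof of Theorem \ref{T}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
If $L(\frac12)\ne0$, some period is non-zero. In its formula $\alpha_v\ge0$, while $\mathcal L_v$, $\Delta_G/\Delta_H$ and $L(1,\Ad)$ are positive. This gives (1).

For (2) we must show that $m(\pi_v)\ne0$ implies $\alpha_v\ne0$. By Proposition \ref{loc} and Lemma \ref{WF}, $\alpha_v\neq0$ for some pair $(V_v,\pi_v)$ with parameter $\Pi_v$. At most one such pair has $m(\pi_v)\ne0$. This is clear if $E_v$ is split, follows from \cite{GI,X2} if $K_v$ is split, and is Proposition \ref{uniq} otherwise.
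\end{proof}

\end{document}
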